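\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\pd}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\vn}{\mathbf n}
\newcommand{\nn}[1]{[\![#1]\!]}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\title{Shoreline Problems for the Two-dimensional Green--Naghdi Equations:
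Local Well-posedness Uniformly in the Shallowness Parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the Green--Naghdi equations in two horizontal dimensions when the depth vanishes along a free shoreline. For smooth data with small contact angle satisfying the Taylor sign condition, we prove existence, uniqueness, and Lipschitz dependence on the data, on a time interval independent of the shallowness parameter $\mu$. The solutions converge at rate $O(\mu)$ to those of the Saint-Venant system, shoreline included. For compatible data, existence and uniqueness hold at any contact angle.

The proof treats the water layer as a non-isentropic gas in a physical vacuum, whose entropy depends on the acceleration.
\end{abstract}

\tableofcontents

\section{Introduction}
Consider a layer of water of depth $h(t,x)$, $x\in\R^2$, above a bottom of height $b(t,x)$. Let $v$ be the depth-averaged horizontal velocity and $D_t=\pd_t+v\cdot\nabla$. The dimensionless Green--Naghdi equations \cite{GN,MS} are
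\begin{equation}\label{GN}
\begin{cases}
D_th+h\Div v=0,\\
hD_tv+\nabla(h^2G)+h\Pi\nabla b=0,
\end{cases}
\end{equation}
where
\begin{equation}\label{GPi}
G=\tfrac12+\mu\big(\tfrac12D_t^2b+\tfrac13D_t^2h\big),\qquad
\Pi=1+\mu\big(D_t^2b+\tfrac12D_t^2h\big).
\end{equation}
Here $h^2G$ is the depth-integrated pressure, $h\Pi$ is the pressure on the bottom, and $\mu\in[0,1]$ is the shallowness parameter. The case $\mu=0$ is the Saint-Venant system.

In the \emph{shoreline problem}, the wet region $\Om_t=\{h>0\}$ is unknown. Its boundary $\Gamma_t$ moves with the fluid, and
\[
h(t,x)\simeq\dist(x,\Gamma_t)\quad\text{in }\Om_t.
\]
The value of $\sqrt\mu\,|\nabla h|$ on $\Gamma_t$ measures the contact angle between the water surface and the bottom.

\subsection{Backgrounds and Related Works}

\subsubsection{Green--Naghdi equations with positive depth}
When $h$ is bounded from below, local well-posedness is due to \textsc{Li} \cite{Li} and \textsc{Israwi} \cite{Is} in one dimension. In two dimensions it was proved by \textsc{Alvarez-Samaniego and Lannes} \cite{AL} with a Nash--Moser scheme, and by \textsc{Duch\^ene and Israwi} \cite{DI} with energy methods. The survey \cite{La} discusses the model and its use in coastal oceanography.

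\subsubsection{Physical vacuum problems}
For $\mu=0$, the shoreline problem is the physical vacuum problem for a gas with adiabatic index $2$. That problem was solved by \textsc{Coutand and Shkoller} \cite{CS} and \textsc{Jang and Masmoudi} \cite{JM}, and at low regularity by \textsc{Ifrim and Tataru} \cite{IT}. \textsc{Liu and Luo} \cite{LL} extended the last result to non-isentropic gases. They introduced a renormalized pressure $q$ and an entropy variable $\sigma$ for which the pressure force is $\sigma\nabla q$, and they based their estimates on a weighted energy for the linearized system in these variables.

\subsubsection{Shoreline problems with dispersion}
The closest work is that of \textsc{Lannes and M\'etivier} \cite{LM}. They solved the shoreline problem for \eqref{GN} in one horizontal dimension, uniformly in $\mu$, for small contact angles. They also showed that the dispersive terms degenerate at the shoreline, and that the topography makes the problem fully nonlinear. For water waves with an emerging bottom, see \cite{dP,MW}. To our knowledge, the shoreline problem for \eqref{GN} has remained open in two dimensions, and no existence theorem was available at large contact angles.

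\subsubsection{Main motivations}
In two dimensions the shoreline is a curve of unknown shape and the flow has vorticity. The dispersive operator controls only the divergence of the velocity, and that control is lost both as $h\to0$ and as $\mu\to0$.

We use the variables of \cite{LL} to handle these degeneracies. The pressure $h^2G$ is that of a gas with density $h$ and entropy $\log G$. This entropy is not transported, but the associated pair $(q,\sigma)$ still splits the linearized operator into two parts. With the entropy frozen, one obtains the gas dynamical operator, whose singular terms form a perfect square. The variation of the entropy and of the bottom pressure adds a positive term to the kinetic energy. This term is of lower order in the boundary behavior of solutions, at the cost of time and conormal derivatives. Hence the linear theory needs no condition on the contact angle.

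Several other tools are borrowed. Lagrangian coordinates, conormal derivatives and Hardy inequalities were used for this problem in \cite{LM}. The good unknown is that of \textsc{Alinhac} \cite{Al}. The iteration is a classical form of the Nash--Moser scheme \cite{SR}, a method applied to other free boundary flows in \cite{Lin,Tr}.

\subsection{Reformulation of the Problems}
Throughout, $\Om\subset\R^2$ is a bounded open set with smooth boundary, and $b$ is smooth with all derivatives bounded. Fix $r\in C^\infty(\overline\Om)$, positive in $\Om$ and equal to $\dist(\cdot,\pd\Om)$ in a collar of the boundary. The initial data satisfy
\begin{equation}\label{data}
h_0,v_0\in C^\infty(\overline\Om),\qquad h_0|_{\pd\Om}=0,\qquad h_0\ge c_0r,\quad c_0>0.
\end{equation}
Let $\eta(t,y)$ be the flow map, and put
\[
F=\nabla\eta,\quad J=\det F,\quad \mathsf Q=JF^{-T},\quad \nabla_\eta=F^{-T}\nabla,\quad B=b(t,\eta).
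\]
Derivatives of $b$ are evaluated at $(t,\eta)$. The first equation in \eqref{GN} gives $h=h_0/J$, and \eqref{GPi} becomes
\[
G=\tfrac12+\mu(\tfrac12B_{tt}+\tfrac13h_{tt}),\qquad \Pi=1+\mu(B_{tt}+\tfrac12h_{tt}).
\]
The shoreline problem is then
\begin{equation}\label{lag}
\cF(\eta)=0\ \text{ in }[0,T]\times\Om,\qquad \eta(0,y)=y,\quad\eta_t(0,y)=v_0(y),
\end{equation}
where, with $\check G=G/J^2$,
\begin{equation}\label{F}
\begin{aligned}
\cF(\eta)&=\eta_{tt}+h^{-1}\nabla_\eta(h^2G)+\Pi\nabla b\\
&=\eta_{tt}+2\check G\,\mathsf Q\nabla h_0+h_0\mathsf Q\nabla\check G+\Pi\nabla b.
\end{aligned}
\end{equation}
Where $G>0$, the variables of \cite{LL} are
\begin{equation}\label{qsigma}
\sigma=\sqrt G,\qquad q=2h\sigma,\qquad\text{so that}\quad h^{-1}\nabla_\eta(h^2G)=\sigma\nabla_\eta q.
\end{equation}
On $\pd\Om$ one has $2G=1+\mu B_{tt}$. Positivity of this effective gravity is the \emph{Taylor sign condition}.

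\subsection{Function Spaces}
Write $a^\perp=(-a_2,a_1)$ and
\[
\nu=\nabla r,\qquad\tau=\nu^\perp,\qquad\pd_r=\nu\cdot\nabla,\qquad\pd_\tau=\tau\cdot\nabla.
\]
The \emph{conormal fields} are $Z\in\{\pd_t,\pd_\tau,r\pd_1,r\pd_2\}$, and $Z^I$ denotes a product of $|I|$ of them. On $[0,T]\times\Om$, set
\[
|u|_k=\sum_{|I|\le k}\sup|Z^Iu|,\qquad \|u\|_k=|u|_k+|\nabla u|_k.
\]
The derivatives that occur are required to be continuous in $[0,T]\times\Om$. For $\lambda\in\R$ and an integer $p\ge1$, define
\[
\cO^\lambda=\{u:|r^{-\lambda}u|_k<\infty\ \text{for all }k\},\qquad
\cA^p=\{u:\pd^\gamma u\in\cO^0\ \text{for }|\gamma|\le p\},
\]
where $\pd^\gamma$ is a spatial derivative. The same notation is used for functions of $y$ alone. A function is \emph{flat} if all its time derivatives vanish at $t=0$.

\begin{defi}
A map $\eta$ is an \emph{admissible state of order $m$} on $[0,T]$ if
\[
\cN_m(\eta):=\|\eta\|_m+\|J\|_m<\infty,\qquad \inf J>0,\qquad \inf_{[0,T]\times\pd\Om}(1+\mu B_{tt})>0.
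\]
\end{defi}

\begin{defi}
The data are \emph{compatible to order $K\ge2$} if there are $\eta_2,\dots,\eta_K\in\cA^2(\Om)$ such that
\[
\eta^{(K)}=y+tv_0+\sum_{j=2}^K\frac{t^j}{j!}\eta_j
\quad\text{satisfies}\quad
\pd_t^j\cF(\eta^{(K)})|_{t=0}=0\quad(0\le j\le K-2).
\]
\end{defi}

The fields $\eta_j$ are determined by the data (see \S\ref{sec:uni}). In particular, so is the initial acceleration $\eta_2$. The Taylor sign condition for the data reads
\begin{equation}\label{taylor}
1+\mu\big(b_{tt}+2v_0\cdot\nabla b_t+\nabla^2b(v_0,v_0)+\eta_2\cdot\nabla b\big)\ge c_0
\quad\text{on }\{0\}\times\pd\Om.
\end{equation}

\subsection{Main Results}
Below, $m_0$ is an absolute integer.

\begin{theorem}[Uniqueness]\label{thm:uni}
For data satisfying \eqref{data} and $\mu\in[0,1]$, problem \eqref{lag} has at most one solution on $[0,T]$ that is an admissible state of order $m_0$.
\end{theorem}

\begin{theorem}[Local Well-posedness]\label{thm:lwp}
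For each $m\ge m_0$ there are $\varepsilon_m>0$ and an integer $N$, depending only on $m$, with the following properties. Assume \eqref{data}, $\mu\in[0,1]$, $\|(h_0,v_0)\|_{C^N}\le M$, and
\begin{equation}\label{angle}
\sqrt\mu\,|\nabla h_0|\le\varepsilon_m\quad\text{on }\pd\Om.
\end{equation}
Then the data are compatible to order two, so that \eqref{taylor} is meaningful. Assume also \eqref{taylor}. There are $T,C>0$, depending only on $m,\Om,b,c_0,M$, such that:
\begin{enumerate}
\item[(i)] Problem \eqref{lag} has an admissible solution on $[0,T]$ with $\cN_m(\eta)\le C$.
\item[(ii)] If $(\tilde\mu,\tilde h_0,\tilde v_0)$ satisfies the same assumptions, then
\[
\|\eta-\tilde\eta\|_1\le C\big(|\mu-\tilde\mu|+\|(h_0-\tilde h_0,v_0-\tilde v_0)\|_{C^N}\big).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Since $\eta(t)-y=O(t)$ in $W^{1,\infty}$, the map $\eta(t)$ is bi-Lipschitz for small $T$. We therefore obtain a classical solution of \eqref{GN} in $\Om_t=\eta(t,\Om)$. The shoreline is of class $C^m$, and $h,v,D_tv$ are Lipschitz up to it. No smallness is required of the velocity or of the slope of the bottom.
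\end{remark}

\begin{cor}[Shallow Water Limit]\label{cor:sw}
For any data satisfying \eqref{data}, there are $\mu_0,T,C>0$ such that the solutions $\eta^\mu$, $0\le\mu\le\mu_0$, exist on $[0,T]$ and satisfy $\|\eta^\mu-\eta^0\|_1\le C\mu$. In particular, $\Gamma_t^\mu$ and $\Gamma_t^0$ are at Hausdorff distance at most $C\mu$.
\end{cor}

Condition \eqref{angle} serves only to make smooth data compatible.

\begin{theorem}[Arbitrary Contact Angles]\label{thm:any}
Let $m\ge m_0$, and assume \eqref{data} and $\mu\in[0,1]$.
\begin{enumerate}
\item[(i)] There is $K=K(m)$ such that all data compatible to order $K$ and satisfying \eqref{taylor} admit a solution of \eqref{lag} that is admissible of order $m$. Its lifespan and $\cN_m(\eta)$ are controlled by $m,\Om,b,c_0$, a $C^{N(m)}$ norm of $(h_0,v_0)$, and finitely many $\cA^2$ seminorms of the $\eta_j$, uniformly in $\mu$.
\item[(ii)] Let $v_0=0$ and $b=b_0(x)+\epsilon b_1(t,x)$, where $h_0+b_0$ is constant in $\Om$ and $b_1$ is flat. For every $T>0$ there is $\epsilon_0>0$, independent of $\mu$, such that an admissible solution of order $m$ exists on $[0,T]$ whenever $|\epsilon|\le\epsilon_0$.
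\end{enumerate}
\end{theorem}

\begin{remark}
Part (ii) describes the run-up, on a beach of any slope, of waves generated by a motion of the bottom. In all these results, derivatives are lost between data and solution. We do not optimize $m_0$, $N$ or $\varepsilon_m$, and we do not treat incompatible data with large contact angle.
\end{remark}

\subsection{Outline of the Arguments}
In \S\ref{sec:lin} we parametrize the admissible states by a linear space and put the linearized system in symmetric form. Tame estimates are proved in \S\ref{sec:est}, first in a weighted $L^2$ space and then pointwise up to the shoreline. They yield uniqueness in \S\ref{sec:uni} and existence for compatible data in \S\ref{sec:ex}. Finally, \S\ref{sec:smooth} studies the dispersive operator and completes the proof of Theorem \ref{thm:lwp}. All constants are uniform in $\mu\in[0,1]$.

\section{State Spaces and Linearized Systems}\label{sec:lin}

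\subsection{Conormal Calculus}
Let $y'$ be the nearest boundary point to $y$. In the coordinates $(t,y',\log r)$ the collar is a half-cylinder, on which the conormal fields are equivalent to the coordinate derivatives. Hence the norms $|\cdot|_k$ satisfy the usual interpolation, product and composition inequalities. Put
\[
L^2_*=L^2(\Om,r\,dy),\qquad \|u\|_{H^k}=\sum_{|I|\le k}\|Z^Iu\|_{L^2(0,T;L^2_*)}.
\]
These norms also interpolate, and Sobolev's inequality on the cylinder gives
\begin{equation}\label{sob}
|ru|_k\lesssim\|u\|_{H^{k+2}}.
\end{equation}
A function vanishing to high order at $t=0$ can be extended by zero to $t<0$. For such functions, the constants in these inequalities on $[0,T']$ are independent of $T'\le T$.

We call a map \emph{tame} if, for an absolute integer $\ell$ and all $k$, the $k$-th norm of its value is at most $C_k$ times one plus the $(k+\ell)$-th norm of its argument. This is required when the $\ell$-th norm of the argument is bounded and all denominators are bounded below. For a linear map $u\mapsto u'$ with coefficients depending on $\eta$, it means
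\[
(u')_k\le C_k\big((u)_{k+\ell}+\cN_{k+\ell}(\eta)(u)_\ell\big),
\]
where $(\cdot)_k$ stands for the relevant norms. Compositions of tame maps are tame. We enlarge $\ell\ge2$ finitely many times without comment.

Functions on $\pd\Om$ are extended to the collar so as to be constant along normals. We write $u^\flat$ for the extension of $u|_{\pd\Om}$.

\begin{lemma}\label{lem:calc}
The following hold, with tame bounds.
\begin{enumerate}
\item[(a)] $\cA^p=C^\infty+\cO^p$, where $C^\infty$ means smooth up to the boundary. Each $\cA^p$ is an algebra preserved by the conormal fields. If $u\in\cA^1$, then $u-u^\flat\in\cO^1$ in the collar.
\item[(b)] If $\nabla u\in\cO^\lambda$ and $u$ is controlled away from $\pd\Om$, then $u\in\cO^{\lambda+1}$ for $\lambda<-1$, and $u\in\cO^0$ for $\lambda>-1$.
\item[(c)] For $a>0$, the solutions of $(r\pd_r+a)u=g$ in the collar are
\[
u=\int_0^1x^{a-1}g(t,y',xr)\,dx+c(t,y')r^{-a}.
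\]
The integral operator preserves $\cA^1$, and preserves $\cO^\lambda$ for $\lambda>-a$.
\item[(d)] Let $a_0,a_1\in\cA^1$. If $\phi$ is flat and $\phi_{tt}+a_1\phi_t+a_0\phi$ belongs to $\cO^\lambda$ or to $\cA^1$, then $\phi$ belongs to the same space.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Taylor's formula in $r$ and the Leibniz rule, and (b) from integration in $r$. The operator in (c) commutes with $\pd_t,\pd_{y'},r\pd_r$, while $\pd_r$ changes $a$ into $a+1$.

For (d), write the equation as a first order system and apply $Z^Ir^{-\lambda}$. The commutators are bounded by the product inequality, and Gr\"onwall's lemma gives the bound in $\cO^\lambda$. For $\cA^1$, apply this first to $\phi$ and then to $\nabla\phi$.
\end{proof}

\subsection{State Spaces}
The vector $\vn=\mathsf Q\nu$ involves only a tangential derivative of $\eta$:
\begin{equation}\label{normal}
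\vn=-(\pd_\tau\eta)^\perp,\qquad J=\vn\cdot\pd_r\eta,\qquad
\mathsf Q\nabla u=\vn\,\pd_ru+(\pd_r\eta)^\perp\pd_\tau u.
\end{equation}
The last two identities hold in the collar. Thus $\eta\in\cA^1$ implies $\vn\in\cA^1$, although $F$ is only in $\cO^0$. Consequently,
\begin{equation}\label{gain}
\mathsf Q\nabla(ru)=u\vn+r\mathsf Q\nabla u\in\cA^1\quad\text{for all }u\in\cA^1.
\end{equation}
If also $J\in\cA^1$ and $\inf J>0$, then $G,\check G,\Pi\in\cA^1$. By \eqref{F} and \eqref{gain}, $\cF(\eta)$ lies in $\cA^1$ and depends tamely on $(\eta,J)$.

The condition $J\in\cA^1$ is nonlinear. We straighten it as follows. Fix a smooth unit field $e$ on $\pd\Om$, and a cutoff $0\le\kappa(r)\le1$ supported in the collar and equal to one near $\pd\Om$. Define
\[
X=\{z\in\cA^1:\kappa\pd_r(e\cdot z)\in\cA^1\},\qquad \nn z_k=\|z\|_k+\|\kappa\pd_r(e\cdot z)\|_k.
\]
For $z\in\cA^1$, let $\vn^\flat=-((\pd_\tau z)^\perp)^\flat$. On the set where $\inf\vn^\flat\cdot e>0$, put
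\begin{equation}\label{chart}
\Psi(z)=z+\kappa\,\frac{(e-\vn^\flat)\cdot(z-z^\flat)}{\vn^\flat\cdot e}\,e.
\end{equation}

\begin{lemma}\label{lem:chart}
The map $\Psi$ is a bijection of this set, and it is local in time. The maps $\Psi$, $\Psi^{-1}$ and their derivatives are tame on $\cA^1$. Moreover,
\begin{equation}\label{Jchart}
J(\Psi(z))=\kappa\pd_r(e\cdot z)+R(z),
\end{equation}
where $R$ and its derivatives are tame on $\cA^1$. Hence $J(\Psi(z))\in\cA^1$ if and only if $z\in X$. Likewise, the variation of $J$ in the direction $\Psi'(z)w$ belongs to $\cA^1$ if and only if $w\in X$.
\end{lemma}

\begin{proof}
The map $\Psi$ preserves boundary values, and therefore $\vn^\flat$. It acts on $z-z^\flat$ by a matrix depending only on these values, with determinant $1-\kappa+\kappa/(\vn^\flat\cdot e)>0$. This gives the inverse and the tame bounds.

Let $\eta=\Psi(z)$. Where $\kappa=1$, we have $\vn^\flat\cdot(\eta-z^\flat)=e\cdot(z-z^\flat)$. Apply $\pd_r$ and use \eqref{normal} to get
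\[
J=\pd_r(e\cdot z)+(\vn-\vn^\flat)\cdot\pd_r\eta.
\]
The last term is in $\cO^1\subset\cA^1$. Away from $\pd\Om$ all derivatives are conormal, so \eqref{Jchart} follows. Its derivative in $z$ gives the last assertion.
\end{proof}

We write $\cG=\cF\circ\Psi$. Where $\inf J>0$, this map and its first two derivatives are tame from $X$ to $\cA^1$.

\subsection{The Linearized System}
Let $\eta$ be admissible, let $\xi$ be a variation of $\eta$, and put $\zeta=\mathsf Q^T\xi$. By Piola's identity,
\begin{equation}\label{var}
\delta J=\Div\zeta,\qquad \Theta:=\Div_\eta\xi=\frac{\Div\zeta}{J},\qquad \delta h=-h\Theta,\qquad \delta B=\nabla b\cdot\xi.
\end{equation}
Furthermore,
\[
\delta G=\mu(\tfrac12\delta B+\tfrac13\delta h)_{tt},\qquad \delta\Pi=\mu(\delta B+\tfrac12\delta h)_{tt}.
\]
The derivative $\cL=\cF'(\eta)$ is
\begin{equation}\label{L}
\cL\xi=\xi_{tt}+h^{-1}\nabla_\eta(h^2\delta G)+\delta\Pi\,\nabla b+\Pi\nabla^2b\,\xi+\cS_G\xi,
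\end{equation}
where $\cS_G\xi$ is the variation of $h^{-1}\nabla_\eta(h^2G)$ with $G$ frozen. We use the identity
\[
\delta(\nabla_\eta u)=\nabla_\eta(\delta u-\xi\cdot\nabla_\eta u)+(\nabla_\eta^2u)\xi.
\]
With $P=h^2G$, it gives
\begin{equation}\label{S}
h\,\cS_G\xi=-\nabla_\eta(2P\Theta+\xi\cdot\nabla_\eta P)+(\nabla_\eta^2P)\xi+\Theta\nabla_\eta P.
\end{equation}
This expression is linear in $G$.

Since $G$ is Lipschitz and positive on $\pd\Om$, it is bounded below in a smaller collar. Take a cutoff $0\le\kappa_1\le1$ supported there and equal to one near $\pd\Om$, and set
\[
\widetilde G=\tfrac12+\kappa_1(G-\tfrac12).
\]
Then $\inf\widetilde G>0$. The difference $G-\widetilde G$ vanishes near $\pd\Om$ and carries a factor $\mu$. From now on, $\sigma$ and $q$ are defined by \eqref{qsigma} with $\widetilde G$ in place of $G$. Linearizing $\sigma\nabla_\eta q$ with $\sigma$ frozen, we obtain
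\begin{equation}\label{good}
\cS_{\widetilde G}\,\xi=\sigma\nabla_\eta s+\sigma(\nabla_\eta^2q)\xi,\qquad
s=-q\Theta-\xi\cdot\nabla_\eta q=-J^{-1}\Div(q\zeta).
\end{equation}
The function $\hat q=q/r$ is in $\cA^1$ and is bounded below. Thus \eqref{gain} gives
\begin{equation}\label{hess}
\nabla_\eta q\in\cA^1,\qquad \nabla_\eta^2q\in\cO^0.
\end{equation}
This is the benefit of \eqref{qsigma}: the singular coefficient $h^{-1}\nabla^2_\eta P$ in \eqref{S} has been replaced by a bounded one.

Introduce the time-independent operators
\[
D\zeta=r^{-1}\Div(r\zeta),\qquad \Lambda\zeta=(\zeta,\sqrt\mu\,rD\zeta),\qquad \Lambda'\zeta=(\zeta,\sqrt r\,D\zeta).
\]
Then $|\Lambda\zeta|\lesssim|\Lambda'\zeta|$, and
\begin{equation}\label{sD}
s=-\frac qJ\,(D\zeta+\zeta\cdot\nabla\log\hat q).
\end{equation}
Denote the inner product of $L^2_*$ by $\langle\cdot,\cdot\rangle$.

\begin{lemma}\label{lem:weak}
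The equation $\cL\xi=f$ is equivalent to
\begin{equation}\label{W}
\langle\mathsf A\Lambda\zeta_{tt}+\mathsf B\Lambda\zeta_t+\mathsf E\Lambda\zeta,\Lambda\psi\rangle
+\langle\mathsf C\Lambda'\zeta,\Lambda'\psi\rangle=\langle g,\Lambda\psi\rangle+\langle g',\Lambda'\psi\rangle
\end{equation}
for all $\psi\in C_c^\infty(\Om;\R^2)$, with $g=(\frac{h_0}{rJ}F^Tf,0)$ and $g'=0$. The $3\times3$ matrices $\mathsf A,\mathsf B,\mathsf C,\mathsf E$ depend tamely on $\eta$ in the norms $|\cdot|_k$. The matrices $\mathsf A$ and $\mathsf C$ are symmetric and uniformly positive definite.
\end{lemma}

\begin{proof}
Multiply \eqref{L} by $h_0\tilde\psi$, where $\tilde\psi=F\psi/J$, and integrate in $y$. Put
\[
\mathcal K\zeta=\big(\xi,\ \sqrt\mu\,(\delta B+\tfrac12\delta h),\ \sqrt{\mu/12}\;\delta h\big),
\]
and define $\mathcal K\psi$ by \eqref{var} with $(\tilde\psi,\psi)$ in place of $(\xi,\zeta)$. After one integration by parts, the first three terms of \eqref{L} give
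\[
\int h_0\big(\xi_{tt}\cdot\tilde\psi+\delta G\,\delta h[\psi]+\delta\Pi\,\delta B[\psi]\big)\,dy
=\int h_0(\mathcal K\zeta)_{tt}\cdot\mathcal K\psi\,dy.
\]
We have $\xi=F\zeta/J$ and
\[
\sqrt\mu\,\delta h=-\frac{h}{rJ}\big(\sqrt\mu\,rD\zeta-\sqrt\mu\,\zeta\cdot\nu\big).
\]
Hence $\mathcal K=\mathsf K\Lambda$ for a uniformly injective matrix $\mathsf K$ with entries in $\cO^0$. This gives $\mathsf A=(h_0/r)\mathsf K^T\mathsf K$, together with terms of types $\mathsf B$ and $\mathsf E$.

Since $h\sigma=q/2$, the term $\sigma\nabla_\eta s$ contributes
\[
\int\frac{q^2}{2J}(D\zeta+\zeta\cdot\nabla\log\hat q)(D\psi+\psi\cdot\nabla\log\hat q)\,dy.
\]
Adding $\langle\zeta,\psi\rangle$ produces a positive definite form in $\Lambda'\zeta,\Lambda'\psi$, which defines $\mathsf C$. We subtract the added term in $\mathsf E$.

By \eqref{hess}, the terms $\sigma(\nabla^2_\eta q)\xi$ and $\Pi\nabla^2b\,\xi$ are of type $\mathsf E$. By \eqref{S}, the contribution of $\cS_{G-\widetilde G}$ is $\mu$ times a bilinear form in $(\zeta,\Div\zeta)$ and $(\psi,\Div\psi)$, with coefficients vanishing near $\pd\Om$. It is therefore also of type $\mathsf E$.
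\end{proof}

\section{Estimates for the Linearized System}\label{sec:est}

\begin{prop}\label{prop:lin}
Let $\eta$ be admissible of every order on $[0,T]$. For each flat $f\in\cA^1$ there is a unique flat $\xi\in\cA^1$ with $\delta J\in\cA^1$ and $\cL\xi=f$. It satisfies
\begin{equation}\label{tame}
\|\xi\|_k+\|\delta J\|_k\le C_k\big(\|f\|_{k+\ell}+\cN_{k+\ell}(\eta)\|f\|_\ell\big).
\end{equation}
The constant depends only on $k,T,\Om,b,c_0$, $\|h_0\|_{C^{k+\ell}}$, $\cN_\ell(\eta)$, and the lower bounds in the definition of admissibility.

The norms of $\xi,\delta J,f$ may be taken on $[0,T']$, $T'\le T$, with the same constant. The estimate also holds for $f=\cL\xi$ if $\eta$ is admissible of order $k+2\ell$, and $\xi,\delta J$ have finite norms of that order and vanish to that order at $t=0$.
\end{prop}

The proof occupies the next three subsections.

\subsection{Energy Estimates}
Let $\cH$ be the closure of $C_c^\infty(\Om;\R^2)$ in the norm $\|\Lambda'\psi\|_{L^2_*}$. Identity \eqref{W} extends to $\psi\in\cH$. Every bounded field with $rD\zeta$ bounded belongs to $\cH$. Indeed, cutting it off at $r\simeq\epsilon$ causes an error of squared norm $O(\epsilon)$, and one can then mollify.

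Put $U=(\Lambda\zeta_t,\Lambda'\zeta)$. Suppose that $\zeta,\zeta_t\in L^2(0,T;\cH)$ and $U_t\in L^2(0,T;L^2_*)$, and that $U$ and $g'$ vanish at $t=0$. Take $\psi=\zeta_t$ in \eqref{W} and use
\[
\int_0^t\langle g',\Lambda'\zeta_t\rangle=\langle g',\Lambda'\zeta\rangle(t)-\int_0^t\langle g'_t,\Lambda'\zeta\rangle.
\]
The symmetry and positivity of $\mathsf A,\mathsf C$, together with Gr\"onwall's lemma, give
\begin{equation}\label{energy}
\|U(t)\|_{L^2_*}^2\lesssim\int_0^t\|g\|_{L^2_*}^2+\|g'_t\|_{L^2_*}^2.
\end{equation}
This proves uniqueness.

\subsection{Conormal Estimates and Solvability}\label{sec:con}
For a spatial conormal field $Z$, the function $DZ=\Div Z+Zr/r$ is smooth on $\overline\Om$. The Lie bracket $[Z,\zeta]=Z\zeta-(\zeta\cdot\nabla)Z$ satisfies
\[
D[Z,\zeta]=Z(D\zeta)-\zeta\cdot\nabla(DZ).
\]
It follows that
\begin{equation}\label{comm}
\Lambda[Z,\zeta]=(Z+\mathsf R)\Lambda\zeta,\qquad \Lambda'[Z,\zeta]=(Z+\mathsf R')\Lambda'\zeta,
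\end{equation}
with matrices $\mathsf R,\mathsf R'\in\cO^0$ independent of $\eta$.

Replace $\psi$ by $[Z,\psi]$ in \eqref{W}, use \eqref{comm}, and integrate $Z$ by parts. We find that $[Z,\zeta]$ again solves \eqref{W}, with the same coefficients and new sources. The commutator terms in the new $g$ contain only $\Lambda\zeta_{tt},\Lambda\zeta_t,\Lambda\zeta$, and those in the new $g'$ contain only $\Lambda'\zeta$. The same holds for $\zeta_t$.

Let $\zeta^I$ be obtained by at most $k$ such operations, and let $g^I,g'^I$ be its sources. Up to fixed factors in $\cO^0$, the functions $g^I$ and $\pd_tg'^I$ are sums of terms
\[
Z^{I_0}g\quad(|I_0|\le k),\qquad (Z^{I_1}a)\,Z^{I_2}U\quad(|I_2|\le k,\ |I_1|+|I_2|\le k+1).
\]
Here $a$ is an entry of $\mathsf A,\mathsf B,\mathsf C$ or $\mathsf E$. By interpolation, the products are bounded in $L^2(0,t;L^2_*)$ by
\[
C_k\big(|a|_1\|U\|_{H^k(0,t)}+|a|_{k+1}\|U\|_{H^0(0,t)}\big).
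\]
Apply \eqref{energy} to each $\zeta^I$ and sum. Then \eqref{comm} and Gr\"onwall's lemma yield
\begin{equation}\label{Hk}
\|U\|_{H^k}\le C_k\big(\|g\|_{H^k}+\cN_{k+\ell}(\eta)\|g\|_{H^0}\big).
\end{equation}

We now construct a solution for which this computation is valid. Use Galerkin's method with a sequence in $C_c^\infty(\Om)$ whose span is dense in $\cH$. The mass matrices are invertible because $\mathsf A>0$. The approximate equations can be differentiated in time, and their solutions are flat. Estimate \eqref{energy} therefore gives in the limit a flat solution $\zeta\in C^\infty([0,T];\cH)$.

Spatial regularity follows from difference quotients. The flow $\varphi_x$ of a spatial conormal field consists of diffeomorphisms of $\overline\Om$. Pull-back of vector fields by $\varphi_x$ preserves $\cH$. By the integrated form of \eqref{comm}, it transforms \eqref{W} into an equation of the same form, whose coefficients differ from the original ones by $O(x)$ in every norm $|\cdot|_k$. The quotient $(\varphi_x^*\zeta-\zeta)/x$ thus solves \eqref{W} with sources controlled by $Zg$, $g$, and time derivatives of $U$. By \eqref{energy}, applied also to its time derivatives, this quotient is bounded in $C^j([0,T];\cH)$ for every $j$. Hence $[Z,\zeta]\in C^\infty([0,T];\cH)$. Repeating the argument gives the same for every $\zeta^I$.

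Finally, \eqref{sob} and \eqref{Hk} show that $\zeta,\xi\in\cO^{-1}$, with tame bounds.

\subsection{Estimates up to the Shoreline}
It remains to improve the power of $r$. We work in a collar in which $\widetilde G=G$. There $\cL\xi=f$ reads
\begin{equation}\label{Lcollar}
\xi_{tt}+\sigma\nabla_\eta s+h^{-1}\nabla_\eta(h^2\delta G)+\delta\Pi\,\nabla b+(\sigma\nabla_\eta^2q+\Pi\nabla^2b)\xi=f.
\end{equation}
We claim that $\xi\in\cO^\lambda$ implies $\xi\in E$ for each of the pairs
\[
(\lambda,E)=(-\tfrac32,\cO^{-1/2}),\quad(-\tfrac12,\cO^0),\quad(0,\cA^1).
\]
In each case, $E$ contains $\cO^{\lambda+1}$ and $\cA^1$. It is also preserved by conormal fields and by multiplication by $\cA^1$.

\paragraph{Step 1: The good unknown.}
The operator $r\nabla$ preserves $\cO^\lambda$. By \eqref{var}, we have $\delta h,\delta G,\delta\Pi\in\cO^\lambda$. Hence
\[
h^{-1}\nabla_\eta(h^2\delta G)=2\delta G\,\nabla_\eta h+h\nabla_\eta\delta G\in\cO^\lambda.
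\]
Equations \eqref{Lcollar} and \eqref{hess} now give $\nabla s\in\cO^\lambda$. By Lemma \ref{lem:calc}(b), or by the definition of $\cA^1$ when $\lambda=0$, we obtain $s\in E$.

\paragraph{Step 2: The normal component.}
By \eqref{sD}, $rD\zeta\in E$. On the other hand,
\[
rD\zeta=(r\pd_r+1)(\zeta\cdot\nu)\mod\cO^{\lambda+1}.
\]
Apply Lemma \ref{lem:calc}(c) with $a=1$. The term $c/r$ is absent, because $\zeta\in L^2_*$ and $E\subset L^2_*$, whereas $1/r\notin L^2_*$. Thus
\[
\vn\cdot\xi=\zeta\cdot\nu\in E,\qquad \delta h=-\frac{h}{rJ}(rD\zeta-\zeta\cdot\nu)\in E.
\]

\paragraph{Step 3: The tangential component.}
Take the scalar product of \eqref{Lcollar} with $\pd_\tau\eta$. By the symmetry of the Hessians,
\begin{equation}\label{tang}
\begin{aligned}
&\pd_\tau\eta\cdot\xi_{tt}+\mu\,\pd_\tau B\,(\nabla b\cdot\xi)_{tt}
+\big(\sigma\pd_\tau(\nabla_\eta q)+\Pi\,\pd_\tau(\nabla b)\big)\cdot\xi\\
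&\qquad=\pd_\tau\eta\cdot f-\sigma\pd_\tau s-h^{-1}\pd_\tau(h^2\delta G)-\tfrac\mu2\,\pd_\tau B\,(\delta h)_{tt}.
\end{aligned}
\end{equation}
All coefficients on the left are in $\cA^1$, by \eqref{hess}. The right side is in $E$ by Steps 1 and 2, since $h^{-1}\pd_\tau(h^2\delta G)\in\cO^{\lambda+1}$.

Write $\xi=\phi\,\pd_\tau\eta+(\vn\cdot\xi)\vn/|\vn|^2$. Then \eqref{tang} gives
\[
\big(|\pd_\tau\eta|^2+\mu(\pd_\tau B)^2\big)\phi_{tt}+a_1\phi_t+a_0\phi\in E,\qquad a_0,a_1\in\cA^1.
\]
The leading coefficient is in $\cA^1$. It is bounded below because $J$ is bounded below and $F$ is bounded. Lemma \ref{lem:calc}(d) yields $\phi\in E$, which proves the claim.

Since $\cO^{-1}\subset\cO^{-3/2}$, three applications of the claim give $\xi\in\cA^1$.

\paragraph{Step 4: The Jacobian.}
We now know that $\delta\mathsf Q,\Theta\in\cO^0$ and $\delta h\in\cO^1$. Hence $\delta G,\delta\Pi\in\cA^1$, and
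\[
\delta\check G=J^{-2}\delta G-2\check G\Theta\in\cO^0.
\]
Linearizing the second expression in \eqref{F}, we find
\[
2\delta\check G\,\mathsf Q\nabla h_0+h_0\mathsf Q\nabla\delta\check G
+2\check G\,\delta\mathsf Q\nabla h_0+h_0\,\delta\mathsf Q\nabla\check G\in\cA^1.
\]
The third term is in $\cA^1$ because $\delta\mathsf Q\,\nu=-(\pd_\tau\xi)^\perp$, and the fourth is in $\cO^1$. By \eqref{normal}, the sum of the first two equals
\[
(h_0/r)\,\vn\,(r\pd_r+2)\delta\check G\mod\cO^1.
\]
Therefore $(r\pd_r+2)\delta\check G\in\cA^1$. Since $\delta\check G$ is bounded, Lemma \ref{lem:calc}(c) gives $\delta\check G\in\cA^1$. As $\check G$ is bounded below in the collar, we conclude that $\Theta$ and $\delta J$ belong to $\cA^1$.

We have used a fixed number of tame operations, so \eqref{tame} follows. Each operation uses only the past of the unknown and only finitely many derivatives. This proves the last two assertions of Proposition \ref{prop:lin}. \qed

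\medskip
Let $X_0$ and $Y_0$ be the spaces of flat elements of $X$ and $\cA^1$. Suppose that $z\in X$ and that $\Psi(z)$ is admissible. By Lemma \ref{lem:chart} and Proposition \ref{prop:lin}, the operator $\cG'(z)=\cL\Psi'(z):X_0\to Y_0$ is bijective, and
\begin{equation}\label{tameG}
\nn w_k\le C_k\big(\|\cG'(z)w\|_{k+\ell}+(1+\nn z_{k+\ell})\|\cG'(z)w\|_\ell\big).
\end{equation}
This estimate also holds on subintervals $[0,T']$, and at finite regularity as in Proposition \ref{prop:lin}. We now fix $\ell$ large enough for all the preceding statements, and set $m_0=12\ell$.

\section{Uniqueness of Solutions}\label{sec:uni}

\subsection{Difference Estimates}
\begin{lemma}\label{lem:diff}
Let $\Psi(z)$ be admissible on $[0,T]$, and let $\nn z_{10\ell}+\nn u_{10\ell}\le M$. Suppose that $u$ vanishes to order $10\ell$ at $t=0$. Then there are $T',C>0$ such that, on $[0,T']$,
\[
\nn u_{2\ell}\le C\|\cG(z+u)-\cG(z)\|_{3\ell}.
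\]
They depend only on $M$, $\inf\vn^\flat\cdot e$, and the quantities listed in Proposition \ref{prop:lin}.
\end{lemma}

\begin{proof}
On $[0,T']$ we have $\nn u_{6\ell}\lesssim T'$. For small $T'$, the segment from $z$ to $z+u$ therefore lies in the domain of $\cG$. By \eqref{tameG} and Taylor's formula,
\[
\nn u_{2\ell}\lesssim\|\cG(z+u)-\cG(z)\|_{3\ell}+\nn u_{4\ell}^2.
\]
Interpolation gives $\nn u_{4\ell}^2\lesssim\nn u_{2\ell}\nn u_{6\ell}\lesssim T'\nn u_{2\ell}$. This term is absorbed when $T'$ is small.
\end{proof}

\subsection{Initial Time Derivatives}
Put $\eta_j=\pd_t^j\eta(0)$ and $\beta=\nabla b(0,\cdot)$. Differentiating \eqref{F} at $t=0$ gives the recursion
\begin{equation}\label{rec}
\mathcal M\eta_{j+2}=R_j(\eta_1,\dots,\eta_{j+1}),\qquad j\ge0.
\end{equation}
Here $R_j$ is a polynomial in $\mu,h_0,\nabla h_0$ and the derivatives of order at most two of its arguments, with coefficients smooth on $\overline\Om$. The dispersive operator is
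\begin{equation}\label{M}
\mathcal Mu=u+\frac\mu{h_0}\nabla\Big(h_0^2\big(\tfrac12\beta\cdot u-\tfrac13h_0\Div u\big)\Big)
+\mu\beta\big(\beta\cdot u-\tfrac12h_0\Div u\big).
\end{equation}
For $\psi\in C_c^\infty(\Om)$, the integral $\int h_0\,\mathcal Mu\cdot\psi\,dy$ equals
\begin{equation}\label{Mform}
\int h_0\Big[u\cdot\psi+\mu\big(\beta\cdot u-\tfrac{h_0}2\Div u\big)\big(\beta\cdot\psi-\tfrac{h_0}2\Div\psi\big)
+\tfrac{\mu}{12}h_0^2\Div u\Div\psi\Big]dy.
\end{equation}
Lipschitz fields belong to $\cH$, so we may take $\psi=u$ for such a field. Thus $\mathcal M$ is injective on Lipschitz fields, and the $\eta_j$ are determined by the data.

\begin{proof}[Proof of Theorem \ref{thm:uni}]
Let $\eta,\tilde\eta$ be two solutions, and let $t_0$ be the largest time up to which they agree. Suppose that $t_0<T$. Their time derivatives of order less than $m_0$ agree at $t_0$. This follows from continuity if $t_0>0$, and from \eqref{rec} if $t_0=0$.

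Choose a smooth unit field $e$ close to $\vn/|\vn|$ on $\{t_0\}\times\pd\Om$. On a short interval starting at $t_0$, Lemma \ref{lem:chart} gives $\eta=\Psi(z)$ and $\tilde\eta=\Psi(z+u)$. Lemma \ref{lem:diff} makes no assumption on the initial value of $\eta$, so it applies with initial time $t_0$. It gives $u=0$ on a further interval, contrary to the choice of $t_0$.
\end{proof}

\section{Existence for Compatible Data}\label{sec:ex}
From now on, $e=\nu$.

\subsection{Regularization Operators}
By Taylor's formula in $r$, each $w\in X$ has a linear decomposition
\[
w=\kappa w^\flat+\kappa ra\,\nu+ru_1\tau+r^2u_2,
\]
where $a=(\pd_r(\nu\cdot w))^\flat$, $u_1=\kappa\,\tau\cdot(w-w^\flat)/r$, and $u_2\in\cO^0$. The boundary $C^k$ norms of $w^\flat,a$ and the norms $|u_i|_k$ are bounded by $C_k\nn w_k$. Conversely, for arbitrary components, their norms of order $k+2$ bound the norm $\nn{\cdot}_k$ of the right side.

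Extend the components of $w\in X_0$ by zero to $t<0$. Using a partition of unity, convolve them at scale $\theta^{-1}$ in the coordinates $(t,y',\log r)$ in the collar, and in $(t,y)$ elsewhere. Choose a smooth, compactly supported kernel with support in $t>0$, integral one, and sufficiently many vanishing moments. This defines $S_\theta:X_0\to X_0$ for $\theta\ge1$. For indices in any prescribed bounded range,
\begin{equation}\label{smooth}
\begin{aligned}
\nn{S_\theta w}_j&\lesssim\theta^{j-k+\ell}\nn w_k&&(k\le j),\\
\nn{w-S_\theta w}_j&\lesssim\theta^{j-k+\ell}\nn w_k&&(j+\ell\le k).
\end{aligned}
\end{equation}

\subsection{The Iteration Scheme}
Let $z^a\in X$ be such that $\Psi(z^a)$ is admissible on $[0,T_0]$. For small $\delta>0$, the states $\Psi(z^a+z)$ with $\nn z_{2\ell}\le\delta$ are uniformly admissible. On this ball in $X_0$, define
\[
\Phi(z)=\cG(z^a+z)-\cG(z^a)\in Y_0.
\]
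Then
\begin{equation}\label{Phi}
\begin{gathered}
\|\Phi(z)\|_k\le C_k(1+\nn z_{k+\ell}),\\
\|\Phi'(z)w\|_\ell\lesssim\nn w_{2\ell},\qquad
\|\Phi''(z)(w,w)\|_\ell\lesssim\nn w_{2\ell}^2.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:NM}
Let $m\ge2\ell$, $a=m+12\ell$ and $k=2a+11\ell$. There is $\epsilon_*>0$ with the following property. If $f$ belongs to the closure of $Y_0$ in $\|\cdot\|_{k+\ell}$ and $\|f\|_{k+\ell}\le\epsilon_*$, then $\Phi(z)=f$ has a solution with $\nn z_m\le\delta$ that vanishes to order $m$ at $t=0$. The number $\epsilon_*$ depends only on $m,\delta$ and finitely many of the constants in \eqref{tameG}, \eqref{smooth} and \eqref{Phi}.
\end{lemma}

\begin{proof}
Let $\theta_0$ be large, $\theta_{n+1}=\theta_n^{3/2}$, and $\epsilon_*=\theta_0^{-a}$. Choose $f_n\in Y_0$ with $\|f-f_n\|_{k+\ell}\le\frac12\theta_{n+1}^{-a}$. Starting from $z_0=0$, define
\[
w_n=\Phi'(z_n)^{-1}\big(f_n-\Phi(z_n)\big),\qquad z_{n+1}=z_n+S_{\theta_n}w_n.
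\]
We prove by induction that $\nn{z_n}_m\le\delta$ and
\begin{equation}\label{ind}
\|f-\Phi(z_n)\|_\ell\le\theta_n^{-a},\qquad 1+\nn{z_n}_{k+2\ell}\le\theta_n^{8\ell}.
\end{equation}
These bounds hold for $n=0$. If they hold up to $n$, then \eqref{tameG} and \eqref{Phi} give
\[
\nn{w_n}_0\lesssim\theta_n^{-a},\qquad\nn{w_n}_k\lesssim\theta_n^{8\ell}.
\]
By \eqref{smooth},
\[
\nn{S_{\theta_n}w_n}_m\lesssim\theta_n^{-11\ell},\qquad\nn{S_{\theta_n}w_n}_{k+2\ell}\lesssim\theta_n^{11\ell}.
\]
For large $\theta_0$, summing the first bound gives $\nn{z_{n+1}}_m\le\delta$. The second gives the second inequality of \eqref{ind} at step $n+1$, since $\theta_{n+1}^{8\ell}=\theta_n^{12\ell}$. Finally, Taylor's formula yields
\[
\begin{aligned}
\|f-\Phi(z_{n+1})\|_\ell
&\le\|f-f_n\|_\ell+C\nn{w_n-S_{\theta_n}w_n}_{2\ell}+C\nn{S_{\theta_n}w_n}_{2\ell}^2\\
&\le\tfrac12\theta_{n+1}^{-a}+C\theta_n^{11\ell-k}+C\theta_n^{6\ell-2a}.
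\end{aligned}
\]
Both exponents of $\theta_n$ are less than $-3a/2$. The induction therefore closes for large $\theta_0$. The sequence $z_n$ converges in $\nn{\cdot}_m$, and its limit has the stated properties.
\end{proof}

\subsection{Construction of the Solutions}
\begin{proof}[Proof of Theorem \ref{thm:any}]
We apply Lemma \ref{lem:NM} with $m+2\ell$ in place of $m$. Let $k$ be the corresponding index, and set $K=k+\ell+2$.

(i) Since $\eta^{(K)}\in\cA^2$, its Jacobian belongs to $\cA^1$. On an interval $[0,T_0]$ controlled by the data, it satisfies $J\ge\frac12$ and $\vn^\flat\cdot\nu\ge\frac12$, as well as $1+\mu B_{tt}\ge c_0/2$ on $\pd\Om$. Hence $z^a=\Psi^{-1}(\eta^{(K)})$ belongs to $X$.

Let $\chi$ be smooth, equal to one on $[0,1]$ and zero on $[2,\infty)$. Put
\[
f=-\chi(t/T)\,\cF(\eta^{(K)}).
\]
By compatibility, the first $K-1$ Taylor coefficients of $\cF(\eta^{(K)})\in\cA^1$ vanish at $t=0$. Therefore $\|f\|_{k+\ell}\lesssim T$. For the same reason, the flat functions $(1-\chi(t/\epsilon))f$ converge to $f$ in this norm as $\epsilon\to0$.

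For small $T$, Lemma \ref{lem:NM} provides $z$ with $\Phi(z)=f$. Then $\eta=\Psi(z^a+z)$ satisfies $\cF(\eta)=0$ on $[0,T]$. It has the required initial values and is admissible of order $m$. Only finitely many norms of the data were used, and all bounds are uniform in $\mu$.

(ii) Take $T_0=T$ and $z^a(t,y)=y$, so that $\Psi(z^a)=z^a$. For this state, $G=\frac12+O(\epsilon)$. Since $\nabla(h_0+b_0)=0$, the function $f=-\cG(z^a)$ is flat and is $O(\epsilon)$ in each norm $\|\cdot\|_j$. Lemma \ref{lem:NM} applies when $\epsilon$ is small.
\end{proof}

\section{Smooth Data and Dependence on Parameters}\label{sec:smooth}

\subsection{Elliptic Estimates}
\begin{lemma}\label{lem:ell}
Let $p\ge2$ be an integer, and assume that $(p+1)\sqrt\mu\,|\nabla h_0|\le1$ on $\pd\Om$. For each $f\in\cA^p(\Om)$, the equation $\mathcal Mu=f$ has a unique solution $u\in\cA^{p-1}(\Om)$. Each seminorm of $u$ is bounded by finitely many seminorms of $f$. The constants depend only on $p,\Om,b,c_0$ and finitely many derivatives of $h_0$.
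\end{lemma}

\begin{proof}
Uniqueness was shown in \S\ref{sec:uni}.

\paragraph{Step 1: Expansion at the shoreline.}
Put $a=|\nabla h_0|$ on $\pd\Om$. For a smooth field $V(y')$, formula \eqref{M} shows that $\mathcal M(r^jV)-r^j\mathsf M_jV$ is smooth and of order $r^{j+1}$, where
\[
\mathsf M_jV=V+\mu a(j+2)\big(\tfrac12\beta\cdot V-\tfrac13aj\,\nu\cdot V\big)\nu
+\mu\beta\big(\beta\cdot V-\tfrac12aj\,\nu\cdot V\big).
\]
Here $\beta$ is evaluated on $\pd\Om$. For $j\le p$,
\[
\begin{aligned}
V\cdot\mathsf M_jV&=|V|^2+\mu\big(\beta\cdot V+\tfrac a2\nu\cdot V\big)^2
-\mu a^2\big(\tfrac14+\tfrac{j(j+2)}3\big)(\nu\cdot V)^2\\
&\ge\big(1-\tfrac13\mu a^2(j+1)^2\big)|V|^2\ge\tfrac23|V|^2.
\end{aligned}
\]
We can thus choose $V_0,\dots,V_{p-1}$ successively so that
\[
f-\mathcal M\Big(\kappa\sum_{j<p}r^jV_j\Big)\in\cO^p.
\]
It suffices to treat $f\in\cO^p$.

\paragraph{Step 2: Weighted coercivity.}
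Since $h_0/r=a+O(r)$, we have $\mu p^2(h_0/r)^2\le2$ in a collar whose width is independent of $\mu$. Let $0\le\kappa_2(r)\le1$ be supported in this collar and equal to one near $\pd\Om$. Define a weight $\omega(r)>0$, equal to one outside the collar, by
\[
\vartheta:=\nabla\log\omega=-p\kappa_2\nu/r.
\]
Then $\omega$ is a constant multiple of $r^{-p}$ near $\pd\Om$, and $\mu h_0^2|\vartheta|^2\le2$ everywhere.

In \eqref{Mform}, substitute $u=w/\omega$ and replace $\psi$ by $\omega\psi$. This changes $\Div u$ into $\Div w-\vartheta\cdot w$, and $\Div\psi$ into $\Div\psi+\vartheta\cdot\psi$. The resulting form is $\langle\mathsf A_\omega\Lambda w,\Lambda\psi\rangle$, with $\mathsf A_\omega$ uniformly bounded in $\cO^0$. For $\psi=w$ it equals
\[
\int h_0\Big[|w|^2+\mu\big(\beta\cdot w-\tfrac{h_0}2\Div w\big)^2+\tfrac\mu{12}h_0^2(\Div w)^2
-\tfrac\mu3h_0^2(\vartheta\cdot w)^2\Big]dy.
\]
The last term in the bracket is at least $-\frac23|w|^2$. Hence the form is bounded below by $c\|\Lambda w\|_{L^2_*}^2$.

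Since $\omega f\in\cO^0$, the Lax--Milgram theorem gives a solution $w$ in the closure of $C_c^\infty(\Om)$ for this norm. Take difference quotients along conormal flows, as in \S\ref{sec:con}. By \eqref{comm}, their sources are controlled by conormal derivatives of $\omega f$ and by derivatives of $\Lambda w$ already estimated. Thus $Z^Iw\in L^2_*$ for all $I$. Sobolev's inequality gives $w\in\cO^{-1}$, and so $u=w/\omega\in\cO^{p-1}$.
\end{proof}

\subsection{Existence and Lipschitz Dependence}
\begin{proof}[Proof of Theorem \ref{thm:lwp}]
Let $K=K(m)$ be as in Theorem \ref{thm:any}, and set
\[
p=3K+2,\qquad\varepsilon_m=\frac1{p+1},\qquad p_j=p-3(j-1).
\]
The polynomial $R_j$ loses at most two in the index of the spaces $\cA^p$, and $\mathcal M^{-1}$ loses one. Starting from $\eta_1=v_0$, recursion \eqref{rec} and Lemma \ref{lem:ell} give $\eta_j\in\cA^{p_j}$ for $j\le K$, with uniform bounds. Since $p_K=5$, the data are compatible to order $K$. Theorem \ref{thm:any}(i) now proves (i).

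For (ii), let $\Delta$ be the quantity in parentheses in the asserted estimate, with $N$ sufficiently large. We have
\[
\mathcal M(\eta_j-\tilde\eta_j)=(\widetilde{\mathcal M}-\mathcal M)\tilde\eta_j+R_{j-2}-\widetilde R_{j-2}.
\]
The operator $\widetilde{\mathcal M}-\mathcal M$ has order two, with smooth coefficients of size $O(\Delta)$. By induction and Lemma \ref{lem:ell}, $\eta_j-\tilde\eta_j=O(\Delta)$ in each of the finitely many seminorms of $\cA^{p_j-3}\subset\cA^2$ that are needed. Therefore $\nn{z^a-\tilde z^a}_{10\ell}\lesssim\Delta$.

Write the solutions as $\eta=\Psi(z^a+z)$ and $\tilde\eta=\Psi(\tilde z^a+\tilde z)$. By \eqref{F}, the map $\cG$ is Lipschitz on bounded sets in its argument and in $(\mu,h_0)$, with a fixed loss of derivatives. Since $\widetilde\cG(\tilde z^a+\tilde z)=0$ on $[0,T]$, it follows that
\[
\|\cG(z^a+\tilde z)\|_{3\ell}\lesssim\Delta.
\]
Apply Lemma \ref{lem:diff} at $z^a+z$ with $u=\tilde z-z$. After a uniform reduction of $T$, it gives $\nn{\tilde z-z}_{2\ell}\lesssim\Delta$. Lemma \ref{lem:chart} then yields $\|\eta-\tilde\eta\|_1\lesssim\Delta$.
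\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sw}]
For fixed data, \eqref{angle} holds when $\mu$ is small. By Lemma \ref{lem:ell}, $\eta_2$ is then bounded independently of $\mu$. The left side of \eqref{taylor} is thus $1+O(\mu)$, and \eqref{taylor} holds after decreasing $c_0$ and $\mu_0$. Apply Theorem \ref{thm:lwp} with $\tilde\mu=0$ and the same initial data. The bound on the shorelines follows from $\Gamma_t^\mu=\eta^\mu(t,\pd\Om)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} S. Alinhac, \emph{Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels}, Comm. Partial Differential Equations 14 (1989).
\bibitem{AL} B. Alvarez-Samaniego and D. Lannes, \emph{A Nash--Moser theorem for singular evolution equations. Application to the Serre and Green--Naghdi equations}, Indiana Univ. Math. J. 57 (2008).
\bibitem{CS} D. Coutand and S. Shkoller, \emph{Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum}, Arch. Ration. Mech. Anal. 206 (2012).
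\bibitem{dP} T. de Poyferr\'e, \emph{A priori estimates for water waves with emerging bottom}, Arch. Ration. Mech. Anal. 232 (2019).
\bibitem{DI} V. Duch\^ene and S. Israwi, \emph{Well-posedness of the Green--Naghdi and Boussinesq--Peregrine systems}, Ann. Math. Blaise Pascal 25 (2018).
\bibitem{GN} A. E. Green and P. M. Naghdi, \emph{A derivation of equations for wave propagation in water of variable depth}, J. Fluid Mech. 78 (1976).
\bibitem{IT} M. Ifrim and D. Tataru, \emph{The compressible Euler equations in a physical vacuum: a comprehensive Eulerian approach}, Ann. Inst. H. Poincar\'e C 41 (2024); arXiv:2007.05668.
\bibitem{Is} S. Israwi, \emph{Large time existence for 1D Green--Naghdi equations}, Nonlinear Anal. 74 (2011).
\bibitem{JM} J. Jang and N. Masmoudi, \emph{Well-posedness of compressible Euler equations in a physical vacuum}, Comm. Pure Appl. Math. 68 (2015).
\bibitem{La} D. Lannes, \emph{Modeling shallow water waves}, Nonlinearity 33 (2020); arXiv:2001.09655.
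\bibitem{LM} D. Lannes and G. M\'etivier, \emph{The shoreline problem for the one-dimensional shallow water and Green--Naghdi equations}, J. \'Ec. polytech. Math. 5 (2018).
\bibitem{Li} Y. A. Li, \emph{A shallow-water approximation to the full water wave problem}, Comm. Pure Appl. Math. 59 (2006).
\bibitem{Lin} H. Lindblad, \emph{Well posedness for the motion of a compressible liquid with free surface boundary}, Comm. Math. Phys. 260 (2005).
\bibitem{LL} S. Liu and T. Luo, \emph{Physical vacuum problems for the full compressible Euler equations: low-regularity Hadamard-style local well-posedness}, arXiv:2411.17153.
\bibitem{MS} J. Miles and R. Salmon, \emph{Weakly dispersive nonlinear gravity waves}, J. Fluid Mech. 157 (1985).
\bibitem{MW} M. Ming and C. Wang, \emph{Water-waves problem with surface tension in a corner domain II: the local well-posedness}, Comm. Pure Appl. Math. 74 (2021).
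\bibitem{SR} X. Saint Raymond, \emph{A simple Nash--Moser implicit function theorem}, Enseign. Math. 35 (1989).
\bibitem{Tr} Y. Trakhinin, \emph{Local existence for the free boundary problem for nonrelativistic and relativistic compressible Euler equations with a vacuum boundary condition}, Comm. Pure Appl. Math. 62 (2009).
\end{thebibliography}
\end{document}
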